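\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Ent}{\operatorname{Ent}}
\title{Optimal Weak Recovery on Euclidean Random Graphs in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study community detection in the sparse Euclidean block model of Abbe, Baccelli and Sankararaman, in which the nodes form a Poisson point process of intensity $\lambda$ with known locations. Those authors showed that weak recovery requires information to flow from infinity. They asked whether the converse holds, and whether recovery can be possible but computationally hard. We answer both questions in every dimension $d\ge2$, for any number of symmetric communities, and for all connection functions with bounded range and bounded likelihood ratios. The thresholds for information flow from infinity, for weak recovery and for weak recovery in linear time coincide. For all but countably many $\lambda$, the optimal accuracy equals that of a genie who knows every distant label, and linear-time algorithms come arbitrarily close to it. The main step is an analogue for Bayesian inference of the Grimmett--Marstrand theorem of percolation theory, proved by an entropy argument that uses no correlation inequality.
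\end{abstract}

\section{Introduction}

Community detection asks for a hidden partition of the nodes of a graph. For the sparse stochastic block model (SBM), the central questions are when the partition can be estimated better than by chance, how well, and at what computational cost. The answers depend on the number of communities. With two, the statistical and computational thresholds agree \cite{Mas,MNS1,MNS2}. With five or more, recovery can be possible where no efficient algorithm is believed to exist \cite{AS,DKMZ}. Abbe, Baccelli and Sankararaman \cite{ABS,SB} raised the same questions for graphs embedded in Euclidean space, which have many short cycles and to which the tree-based methods of the SBM do not apply.

\medskip
\textbf{Model Overview -} The nodes are the points of a Poisson process of intensity $\lambda$ in a cube of volume $n$. Each has one of $k$ hidden labels. Two nodes at distance $t$ are adjacent with probability $f_{in}(t)$ if their labels agree and $f_{out}(t)$ otherwise. These functions do not depend on $n$, so the average degree is bounded.

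\medskip
\textbf{Problem Statement -} \emph{Weak recovery} is the task of labeling the nodes better than at random, up to renaming the communities, given the graph and the locations. \emph{Information flows from infinity} if, in the infinite graph, the label of a typical node can be guessed better than at random once all the labels beyond an arbitrarily large distance are revealed. For $k=2$, it is shown in \cite{ABS} that weak recovery implies information flow, and that both fail for small $\lambda$ and hold for large $\lambda$. That paper closes by asking whether the two thresholds agree, how the two optimal accuracies are related, whether the optimal accuracy is monotone in $\lambda$, and whether there is a computationally hard phase.

\medskip
\textbf{Main Results and Technical Contributions -} We answer these four questions for connection functions with bounded range and bounded likelihood ratios. Let $\xi(\lambda)$ be the success probability in the information flow problem. No estimator has accuracy above $\xi(\lambda)$ (Theorem \ref{thm:lower}). Above the information flow threshold, linear-time algorithms approach the left limit $\xi(\lambda-)$ (Theorem \ref{thm:main}). This holds for every $k$, so the hard phase predicted for the SBM has no counterpart in Euclidean space.

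\medskip
\textbf{Central Technical Challenges -} The genie supplies a common naming of the communities, which an algorithm has to build for itself. A soft argument shows that information flow allows two regions at distance $\ell$ to be aligned using the data within some distance $R(\ell)$. It gives no useful control on $R(\ell)/\ell$. Alignment errors might therefore form large surfaces, or \emph{walls}, that cut the cube into pieces with unrelated namings. In percolation, such walls are excluded by the Grimmett--Marstrand theorem \cite{GM}, whose proofs explore clusters and use the FKG inequality. Here there are no clusters to explore, and the posterior is a spin glass.

We exclude walls by bounding the information needed to locate them. If $m$ nats locate a wall at one scale, then $C(m+1)$ nats locate most of it at a scale $K$ times finer. The constant $C$ does not depend on $K$, whereas the wall has about $K^{d-1}$ times as many pieces at the finer scale. After enough steps we have predicted a great many local errors from very little information, which is impossible because local errors are nearly independent.

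\subsection{Organization of the paper}
Section \ref{sec:model} defines the model and Section \ref{sec:results} states the results. Section \ref{sec:algo} describes the algorithm, which is analyzed in Section \ref{sec:analysis}. Section \ref{sec:lower} proves the lower bound. Sections \ref{sec:related} and \ref{sec:open} discuss related work and open problems. Three elementary proofs are deferred to the appendices.

\section{Mathematical Framework and Problem Statement}\label{sec:model}

\subsection{The Planted Partition Random Connection Model}
Fix $d\ge2$ and $k\ge2$. Let $\phi$ be a Poisson process of intensity $\lambda$ on $\RR^d$, with independent uniform labels $Z_x\in[k]$. Given these, the graph $G$ joins each pair $x,y\in\phi$ independently, with probability $f_{in}(|x-y|)$ if $Z_x=Z_y$ and $f_{out}(|x-y|)$ otherwise. We write $\phi_n,G_n$ for the restrictions to the centered cube $B_n$ of volume $n$. The following is assumed throughout.

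\begin{assumption}\label{ass}
The measurable functions $f_{in},f_{out}:\RR_+\to[0,1]$ differ on a set of positive measure and vanish on $(1,\infty)$. For some $\kappa<\infty$, the ratios $f_{in}/f_{out}$ and $(1-f_{in})/(1-f_{out})$ lie in $[1/\kappa,\kappa]$, where $0/0:=1$.
\end{assumption}

Any finite range can be rescaled to $1$, and we do not require $f_{in}\ge f_{out}$. The basic example is $f_{in}(t)=a\one_{t\le1}$, $f_{out}(t)=b\one_{t\le1}$ with distinct $a,b\in(0,1)$.

\subsection{The Community Detection Problem}
An estimator $\tau$ labels the nodes of $G_n$ given $(\phi_n,G_n)$ and the model parameters. Its \emph{accuracy} is
\[
\acc(\tau):=\max_{g\in S_k}\frac{\#\{x\in\phi_n: g(\tau_x)=Z_x\}}{|\phi_n|}.
\]
For $k=2$, the overlap of \cite{ABS} is $2\acc(\tau)-1$.

\begin{definition}
The \emph{optimal accuracy} $\acc^*(\lambda)$ is the supremum of the $a$ for which some sequence of estimators has $\PP[\acc(\tau)\ge a]\to1$. \emph{Weak recovery is solvable} if $\acc^*(\lambda)>1/k$.
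\end{definition}

We allow randomized estimators. This does not change $\acc^*$, since the random bits can be fixed for each $n$.

\subsection{The Information Flow from Infinity Problem}
Under the Palm measure $\PP^0$, a node is added at the origin. Put
\[
\xi_t(\lambda):=\EE^0\max_{a\in[k]}\PP^0\big[Z_0=a\,\big|\,\phi,G,(Z_x)_{|x|\ge t}\big],\qquad \xi(\lambda):=\lim_{t\to\infty}\xi_t(\lambda).
\]
The limit exists because $\xi_t$ is non-increasing in $t$. It is non-decreasing in $\lambda$ because an observer can discard nodes at random.

\begin{definition}
\emph{Information flows from infinity} if $\xi(\lambda)>1/k$. We set $\lambda_c:=\inf\{\lambda:\xi(\lambda)>1/k\}$.
\end{definition}

\subsection*{Notation}
A \emph{cell} is a cube $c+[0,1)^d$ with $c\in\ZZ^d$. Edges only join nodes in equal or touching cells. For a cube $D$ made of cells, $D^+$ is $D$ with one more layer of cells. The \emph{partition} of a set of nodes is its division into communities, without their names. Entropy $H$, mutual information $I$ and relative entropy $\KL$ are in nats.

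\section{Main Results}\label{sec:results}

\subsection{Lower Bound for Weak Recovery}
\begin{theorem}\label{thm:lower}
For all $\lambda,\epsilon>0$ and every sequence of estimators, $\PP[\acc(\tau)\ge\xi(\lambda)+\epsilon]\to0$.
\end{theorem}
This is the easy direction. It refines the reduction in \cite{ABS} from weak recovery to information flow.

\subsection{Algorithm and a Matching Upper Bound}
\begin{theorem}\label{thm:main}
For all $\lambda>\lambda_c$ and $\epsilon>0$, there is an algorithm with expected running time $O(n)$ whose output satisfies $\PP[\acc(\tau)\ge\xi(\lambda-)-\epsilon]\to1$.
\end{theorem}

\begin{corollary}\label{cor}
We have $0<\lambda_c<\infty$, and the following hold.
\begin{enumerate}
\item Weak recovery is not solvable for $\lambda<\lambda_c$, and is solvable in linear time for $\lambda>\lambda_c$.
\item $\acc^*(\lambda)=\xi(\lambda)$ for all but countably many $\lambda$. At every such $\lambda$, linear-time algorithms come arbitrarily close to this accuracy.
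\item The function $\acc^*$ is non-decreasing.
\end{enumerate}
\end{corollary}
\begin{proof}
The theorems give $\xi(\lambda-)\le\acc^*(\lambda)\le\xi(\lambda)$ for all $\lambda$; the first inequality is trivial for $\lambda\le\lambda_c$. The three claims follow because $\xi$ is non-decreasing. The bounds on $\lambda_c$ are checked in Appendix \ref{app:nontrivial}.
\end{proof}

\section{Algorithm for Community Detection}\label{sec:algo}

\subsection{Key Idea behind the Algorithm - Local Frames}
We set aside a small fraction of the nodes. In rare places these spare nodes are so dense that they reveal the local partition. We use such places to create \emph{frames}, which are local namings of the communities. The algorithm labels each node in a nearby frame, estimates the permutations relating neighboring frames, and then synchronizes the frames.

\subsection{Notation and Definitions}
Fix intensities
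\[
\lambda_c<\lambda_0<\lambda_1<\lambda_2<\lambda_3<\lambda .
\]
Let $r$ and $s\ge r+2$ be integers. Tile $\RR^d$ by cubic \emph{blocks} of $s^d$ cells, indexed by \emph{sites} $z\in\ZZ^d$. A \emph{placement} chooses in each block a cube $Q_z$ of $r^d$ cells, called a \emph{seed}.

\begin{definition}
The \emph{tagged model} at intensity $\mu$ is the graph at intensity $\mu$, with the nodes of each cell listed in a uniformly random order, together with the following independent choices. Each site has a hidden uniform \emph{frame} $\pi_z\in S_k$. Each non-empty cell $c\subset Q_z$, with first node $x$, shows the \emph{tag} $W_c=\pi_z(\tilde Z_x)$. Here $\tilde Z_x$ equals $Z_x$ with probability $1/2$, and is otherwise a fresh uniform label.
\end{definition}

The observed data $Y$ consist of the ordered locations, the edges and the tags. For a pair of sites $e=(z,z')$, the \emph{relative frame} is
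\[
T_e:=\pi_z\pi_{z'}^{-1}.
\]
Let $N_c$ be the number of nodes in cell $c$. An observer can pass from intensity $\mu$ to $\mu'<\mu$ by keeping the first $\mathrm{Bin}(N_c,\mu'/\mu)$ nodes of each cell. The nodes that survive down to intensity $\lambda_0$ are called \emph{base nodes}.

\subsection{Algorithm Description}
The constants $r,s,L$ are chosen in Section \ref{sec:analysis}. The \emph{territory} of $v\in L\ZZ^d$ is the union of the blocks indexed by $v+\{0,\dots,L-1\}^d$.
\begin{itemize}
\item \emph{Step 1.} Declare each node \emph{core} with probability $\lambda_3/\lambda$, and \emph{spare} otherwise. Use the spare nodes to place seeds and to generate tags for the core nodes (Lemma \ref{lem:sim}).
\item \emph{Step 2.} For neighbors $v,v'$ in $L\ZZ^d$, estimate $T_{(v,v')}$ from nearby data (Proposition \ref{prop:finite}).
\item \emph{Step 3.} For each node $x$ in the territory of $v$, estimate $\pi_v(Z_x)$ from nearby data (Proposition \ref{prop:local}).
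\item \emph{Step 4.} From Step 2, compute estimates $\hat\pi_v$ of the frames, up to a common permutation (Lemma \ref{lem:sync}). Apply $\hat\pi_v^{-1}$ to the labels found in Step 3.
\end{itemize}
We use only those $v$ for which all the required data lie in $B_n$. The $o(n)$ remaining nodes, and any others left unlabeled, get arbitrary labels.

\subsection{Complexity and Implementation}\label{sec:complexity}
Operations on coordinates have unit cost. Each output of Steps 2 and 3 is a measurable function of the nodes, edges and auxiliary uniform variables in a window of fixed size. Outside an event of arbitrarily small probability, it agrees with a function that reads finitely many binary digits of these inputs and returns a default value when the window is too crowded. Steps 1--3 can therefore be carried out by look-ups in a finite table, at the price of an arbitrarily small extra error probability per window. The table depends on the model parameters and on $\epsilon$, but not on $n$. Sorting the nodes into cells and running Step 4 also take expected time $O(n)$.

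\section{Analysis and Proof of the Algorithm}\label{sec:analysis}

\subsection{Proof Roadmap}
The local analysis shows that tags can be simulated, and that any two frames can be aligned from a large enough window (Proposition \ref{prop:local}). The entropy analysis shows that the alignment errors have small entropy, even after conditioning on a rare event (Proposition \ref{prop:entropy}). The global analysis iterates this bound to show that a window proportional to the distance suffices (Proposition \ref{prop:finite}). Renormalization then finishes the proof.

\subsection{Local Analysis}
The first lemma is a version of the common-neighbor test of \cite{ABS}. It is proved in Appendix \ref{app:partition}.

\begin{lemma}\label{lem:partition}
Given a cube of cells $D$, an integer $M$ and $\delta>0$, there is $n_0$ with the following property. Let $V$ be any set of at most $M$ nodes in $D$, with any labels. Add $n_0$ nodes with independent uniform locations in $D^+$ and independent uniform labels. Then the partition of $V$ can be computed, with error probability at most $\delta$, from the locations and the edges touching the new nodes.
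\end{lemma}

\begin{lemma}\label{lem:sim}
For every $r$ there are $s$ and a randomized rule, applied to each block separately, that outputs a seed and its tags with the following property. Frames can be defined block by block so that, conditionally on the placement, the core nodes, frames and tags follow the tagged model at intensity $\lambda_3$ exactly.
\end{lemma}
\begin{proof}
Let $\delta_0=\frac14(2k)^{-r^d}$, and take $n_0$ from Lemma \ref{lem:partition} for a cube of side $r$, with $M=r^d$ and error $\delta_0/2$. In each block fix candidate seeds $Q$ for which the cubes $Q^+$ are disjoint and lie in the block. Call $Q$ \emph{crowded} if $Q^+$ holds at least $n_0$ spare nodes. For large $s$, some candidate is crowded with probability at least $1-\delta_0/2$. Choose $Q_z$ uniformly among the crowded candidates, or among all candidates if none is crowded. By symmetry, $Q_z$ is independent of whether a crowded candidate exists. It is also independent of the core nodes.

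Condition on $Q_z$ and on the core locations. Let $\Pi$ be the partition of the first core nodes of the cells of $Q_z$. Lemma \ref{lem:partition} produces an estimate of $\Pi$, which we take to be arbitrary if $Q_z$ is not crowded. This estimate is the output of a channel $\mathsf C$ with input $\Pi$ and diagonal entries at least $1-\delta_0$. The tags we want are the output of a channel $\mathsf N$ with input $\Pi$ and all entries at least $4\delta_0$.

In the maximum row sum norm, $\|\mathsf C^{-1}-\mathrm{Id}\|\le 2\delta_0/(1-2\delta_0)\le4\delta_0$. So $\mathsf C^{-1}\mathsf N$ has non-negative entries, and its rows sum to one. Passing the estimate through this channel gives tags with exactly the required law. Different blocks use disjoint sets of spare nodes and edges, so their tags are independent given the core graph and its labels. Finally, draw $\pi_z$ from its conditional law, in the tagged model, given the labels and tags in $Q_z$.
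\end{proof}

Until Section \ref{sec:conclude} we work in the tagged model with a fixed placement. All bounds are uniform in the placement.

Consider the infinite graph $(\phi,G)$ of base nodes, and let
\[
\mathcal T:=\bigcap_t\sigma\big(\phi,G,(Z_y)_{|y|\ge t}\big),\qquad p_x(a):=\PP[Z_x=a\mid\mathcal T].
\]
By backward martingale convergence, $p$ is a translation-covariant function of the labeled graph. By the Campbell--Mecke formula, for every cube $D$,
\begin{equation}\label{eq:xi}
\EE\sum_{x\in\phi\cap D}\max_a p_x(a)=\lambda_0\,\xi(\lambda_0)\,|D| .
\end{equation}
The next lemma says that a slightly higher intensity replaces the genie, up to renaming the communities. Write $\phi_D$ for the ordered base nodes in $D$ and $\Pi_D$ for their partition.

\begin{lemma}\label{lem:genie}
For every cube of cells $D$ and every $\delta>0$, there is a randomized rule that reads the graph at intensity $\lambda_1$ in a bounded window, ignores the tags, and outputs vectors $(\hat p_x)_{x\in\phi_D}$ such that $(\phi_D,\Pi_D,\hat p)$ is within $\delta$ of $(\phi_D,\Pi_D,p)$ in total variation.
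\end{lemma}
\begin{proof}
Tile a large cube $\Lambda$ by translates $D_1^+,\dots,D_M^+$ of $D^+$. Let $Y_0$ be the graph of base nodes in $\Lambda^+$, with their ordered locations, and let $S$ be the labels of the base nodes in $\Lambda^+\setminus\Lambda$. The nodes that are not base nodes form an independent Poisson process. Let $O_j$ record those in $D_j^+$, their edges to each other, and their edges to the base nodes of $D_j$. By the chain rule,
\[
\sum_{j\le M} I(O_j;S\mid Y_0,O_{<j})\le H(S\mid Y_0)\le\lambda_0|\Lambda^+\setminus\Lambda|\log k=o(M).
\]
So for some $j$, the term $\iota:=I(O_j;S\mid U)$ with $U:=(Y_0,O_{<j})$ is as small as we like. Draw $S^*$ from the conditional law of $S$ given $U$. By Pinsker's inequality, $(U,O_j,S)$ and $(U,O_j,S^*)$ are within $\sqrt{\iota/2}$ in total variation.

By Lemma \ref{lem:partition} and tightness of $|\phi_D|$, there is $n_0$ such that $(U,O_j)$ determines $\Pi_{D_j}$ with error at most $\delta/4$, given that $O_j$ contains at least $n_0$ nodes. This event has a probability $\alpha>0$ that does not depend on $\Lambda$, and it is independent of $(U,\Pi_{D_j},S,S^*)$. Conditioning on it shows that $(U,\Pi_{D_j},S)$ and $(U,\Pi_{D_j},S^*)$ are within $\alpha^{-1}\sqrt{\iota/2}+\delta/2$. This is at most $\delta$ for large $\Lambda$.

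The field $p$ is a function of the base graph and the labels outside $\Lambda$. Given $(Y_0,S)$, these are independent of the labels inside $\Lambda$. Hence drawing $p$ from its conditional law given $(Y_0,S)$ preserves its joint law with $(\phi_{D_j},\Pi_{D_j})$. Let $\hat p$ be drawn in the same way with $S^*$ in place of $S$, and translate $D_j$ to $D$.
\end{proof}

\begin{proposition}\label{prop:local}
For every $\delta>0$, the following hold for all large $r$, all $s$ and all placements, in the tagged model at intensity $\lambda_1$.
\begin{enumerate}
\item[(a)] There is a non-decreasing function $R(\cdot)$, independent of the placement, with this property. If $e=(z,z')$ and $|z-z'|_1\le\ell$, then the data in the blocks within distance $R(\ell)$ of $z$ determine $T_e$ with error probability at most $\delta$, and the conditional entropy of $T_e$ given these data is at most $\delta$.
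\item[(b)] For each site $z$ and cube of cells $D$, the data in a bounded window yield labels $\hat Z_x$ such that
\[
\EE\,\#\{x\in D:\hat Z_x=\pi_z(Z_x)\}\ge(\lambda_0\xi(\lambda_0)-\delta)|D|.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose first that $p$ is known. Let $\tilde\pi_z$ maximize $\sum_c p_{x_c}(g^{-1}W_c)$ over $g\in S_k$. The sum is over the cells $c\subset Q_z$ that contain a base node, and $x_c$ is the first one. Put $u=g^{-1}\pi_z$. The mean contribution of a cell is smaller for $u$ than for the identity by
\[
\tfrac14\,\EE\Big[\one_{c\text{ contains a base node}}\sum_a\big(p_{x_c}(a)-p_{x_c}(ua)\big)^2\Big].
\]
This is positive when $u$ is not the identity. Indeed, the law of $p_{x_c}$ is invariant under $S_k$, and $p_{x_c}$ is non-uniform with positive probability because $\xi(\lambda_0)>1/k$. By the ergodic theorem, $\delta_1(r):=\PP[\tilde\pi_z\ne\pi_z]\to0$ as $r\to\infty$.

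Estimate $T_e$ by $\tilde\pi_z\tilde\pi_{z'}^{-1}$, and $\pi_z(Z_x)$ by $\tilde\pi_z(\arg\max p_x)$. The first estimate errs with probability at most $2\delta_1(r)$. By \eqref{eq:xi} and Cauchy--Schwarz, the second is correct for at least $\big(\lambda_0\xi(\lambda_0)-(\lambda_0+1)\sqrt{\delta_1(r)}\big)|D|$ nodes on average.

Now take a cube $D'$ containing $D$ and the seeds involved. Given the labeled graph, the joint law of the tags used, $T_e$ and $(\pi_z(Z_x))_{x\in\phi_{D'}}$ depends only on $(\phi_{D'},\Pi_{D'})$. So Lemma \ref{lem:genie} lets us replace $p$ by $\hat p$ with an arbitrarily small loss. For each $\ell$ there are finitely many relative positions of the two seeds, which gives $R(\ell)$. The entropy bound follows from Fano's inequality.
\end{proof}

\subsection{Entropy Analysis}
We now restrict the model to a finite cube $\Lambda$ made of blocks. For a cell $c$, let $\omega_c$ consist of
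\begin{itemize}
\item the count $N_c$;
\item an infinite list of locations and labels, of which the first $N_c$ are used;
\item the noise of the tag;
\item the uniform variables that decide the edges inside $c$ and from $c$ to lexicographically later cells.
\end{itemize}
The $\omega_c$ are independent, and only the law of $N_c$ depends on the intensity. The data in a set of cells $E$ are a function of $\omega_E$ and $\pi$.

Replacing each $\pi_z$ by $h_z\pi_z$ transforms the tags and the posterior law of the frames in the same way. We call this \emph{gauge symmetry}. For a list $A$ of pairs of sites, write $T_A=(T_e)_{e\in A}$, and let $P(T_A\mid Y)$ be the posterior probability of the true value. By gauge symmetry it is a function of $\omega$ alone. The formula for it does not involve the intensity.

\begin{proposition}\label{prop:renyi}
There is $\theta>0$, depending only on $d,k,\kappa,\lambda_1,\lambda_2$, such that for every $\Lambda$ and $A$,
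\[
\EE_{\lambda_2}\big[P(T_A\mid Y)^{-\theta}\big]\le\exp\big(\theta\,H_{\lambda_1}(T_A\mid Y)\big).
\]
Here the subscripts indicate the intensity.
\end{proposition}
\begin{proof}
Let $\mu\in[\lambda_1,\lambda_2]$, $\theta\in(0,\frac12]$ and $F:=P(T_A\mid Y)^{-\theta}$. Define $F^c$ in the same way from the data $Y^c$ in which cell $c$ is emptied. It does not depend on $\omega_c$. The tensorization inequality for $\Ent F:=\EE F\log F-\EE F\log\EE F$ \cite[Chapter 6]{BLM} states that
\begin{equation}\label{eq:tensor}
\Ent F\le\sum_c\EE\big[F\log(F/F^c)-F+F^c\big].
\end{equation}
Below, $C$ denotes constants depending only on $d,k,\kappa,\lambda_2$.

\emph{One cell.} Condition on all counts and locations and on $Y^c$. Let $O$ be the remaining observations, namely the edges touching $c$ and its tag. Put
\[
P(t):=\PP[T_A=t\mid Y^c],\qquad \rho:=\frac{\PP[O\mid T_A=t,Y^c]}{\PP[O\mid Y^c]} .
\]
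Let $\bar\EE$ average over $O$ with the law $\PP[\,\cdot\mid Y^c]$, so that $\bar\EE\rho=1$. Since $F=F^c\rho^{-\theta}$, the conditional expectations of $F\log(F/F^c)-F+F^c$ and of $F^c-F$ are respectively
\begin{equation}\label{eq:two}
\sum_tP(t)^{1-\theta}\,\bar\EE\,\alpha(\rho)\qquad\text{and}\qquad\sum_tP(t)^{1-\theta}\,\bar\EE\,\chi(\rho),
\end{equation}
where
\[
\alpha(\rho):=\rho-\rho^{1-\theta}(1+\theta\log\rho),\qquad\chi(\rho):=\theta+(1-\theta)\rho-\rho^{1-\theta}\ge0 .
\]
Both functions vanish at $\rho=1$, as do their derivatives. Moreover $\chi''>0$ and $\alpha''=\big(\frac\theta{1-\theta}+\theta\log\rho\big)\chi''$. By Taylor's formula, $\alpha\le y\chi$ with $y:=\theta(2+\log_+\rho)$. If $y>2$, then $\theta\log\rho>1$, so that $\chi\ge\rho(\frac12-\frac1e)\ge\rho/8\ge\alpha/8$. In all cases $\alpha\le8\sqrt y\,\chi$.

Let $\Delta(c)$ consist of $c$ and the cells of $\Lambda$ touching it, and let $n_c$ be the number of nodes in $\Delta(c)$. Given the labels and frames, $O$ is independent of $Y^c$. By Assumption \ref{ass}, changing the labels and frames changes the probability of $O$ by a factor of at most $(k+1)\kappa^{n_c^2}$. The same bound holds for $\rho$, so $\sqrt y\le C\sqrt\theta\,(1+n_c)$. Thus \eqref{eq:tensor} and \eqref{eq:two} give
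\begin{equation}\label{eq:cell}
\Ent F\le C\sqrt\theta\sum_c\EE\big[(1+n_c)(F^c-F)\big].
\end{equation}

\emph{Comparison with the derivative in $\mu$.} Let $\Psi(N):=\EE[F\mid N]$, where $N$ is the vector of counts. The second formula in \eqref{eq:two}, applied to the observations brought by one more node, shows that $\Psi$ is non-increasing in each count.

Fix $c$, condition on the counts outside $\Delta(c)$, and let $\psi_j$ be the conditional mean of $\Psi(N)$ given $n_c=j$. Emptying all of $\Delta(c)$ raises $\Psi$ at least as much as emptying $c$. So the $c$-th term in \eqref{eq:cell} is at most the mean of
\[
\sum_{j\ge0}(\psi_j-\psi_{j+1})\,\EE\big[(1+n_c)\one_{n_c>j}\big].
\]
The variable $n_c$ is Poisson with mean $\bar\mu\le3^d\lambda_2$, and therefore
\[
\EE\big[(1+n_c)\one_{n_c>j}\big]\le2\bar\mu\,\PP[n_c\ge j]\le2\bar\mu e^{\bar\mu}\,\PP[n_c=j].
\]
Also, $\psi_j-\psi_{j+1}$ is the mean decrease of $\Psi$, given $n_c=j$, when a node is added to a uniform cell of $\Delta(c)$. Writing $1_c$ for the unit vector at $c$ and summing over $c$, we obtain
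\begin{equation}\label{eq:lsi}
\Ent F\le C\sqrt\theta\sum_{c}\EE\big[\Psi(N)-\Psi(N+1_{c})\big]=-C\sqrt\theta\;\partial_\mu\EE_\mu F .
\end{equation}

\emph{Integration.} Let $\Phi(\mu,\theta):=\log\EE_\mu F=\log\EE_\mu\sum_tP(t\mid Y)^{1-\theta}$. This function is continuously differentiable up to $\theta=0$, and $\Phi(\mu,\theta)/\theta\to H_\mu(T_A\mid Y)$ as $\theta\to0$. Inequality \eqref{eq:lsi} reads
\[
\theta\,\partial_\theta\Phi-\Phi\le-C\sqrt\theta\,\partial_\mu\Phi .
\]
Hence $\Phi(\mu(\theta),\theta)/\theta$ is non-increasing along the curve $\mu(\theta)=\lambda_1+2C\sqrt\theta$, as long as $\theta\le\frac12$ and $\mu(\theta)\le\lambda_2$. Fix such a $\theta>0$. Since $\Phi$ is non-increasing in $\mu$, we get $\Phi(\lambda_2,\theta)\le\theta H_{\lambda_1}(T_A\mid Y)$.
\end{proof}

From now on $Y$ denotes the data in $\Lambda$ at intensity $\lambda_3$. Draw a \emph{replica} $\pi'$ from the posterior law of $\pi$ given $Y$, and let $T'_e$ be its relative frames. Then $(\pi',Y)$ has the same law as $(\pi,Y)$. For $e=(z,z')$ put
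\[
X_z:=\pi_z^{-1}\pi_z',\qquad\Gamma_e:=\one\{X_z\ne X_{z'}\}=\one\{T_e\ne T'_e\}.
\]
The walls of the introduction are the interfaces of the field $X$. By gauge symmetry, $(\omega,X)$ is independent of $\pi$.

Fix $\delta\in(0,1)$, and call $e$ \emph{admissible} if $H_{\lambda_1}(T_e\mid Y)\le\delta$. For such a pair,
\begin{equation}\label{eq:gamma}
\PP[\Gamma_e=1]=\EE\big[1-P(T_e\mid Y)\big]\le H_{\lambda_3}(T_e\mid Y)\le\delta .
\end{equation}
The \emph{cost} of an event $\cE\in\sigma(X)$ of positive probability is $m:=-\log\PP[\cE]$. The next proposition is the key estimate. Its constant does not depend on $r$, $s$, $\delta$, $\Lambda$ or the distances between the sites.

\begin{proposition}\label{prop:entropy}
There is $C_1\ge1$, depending only on $d,k,\kappa,\lambda_1,\lambda_2,\lambda_3$, with the following property. If $\cE\in\sigma(X)$ has cost $m$ and $\QQ:=\PP[\,\cdot\mid\cE]$, then for every list $A$ of admissible pairs,
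\[
H_\QQ(\Gamma_A)\le C_1(\delta|A|+m).
\]
\end{proposition}
\begin{proof}
The ratio $\PP[\mathrm{Poi}(\lambda_3)\ge j]/\PP[\mathrm{Poi}(\lambda_2)\ge j]$ exceeds $1$ for every $j\ge1$ and tends to infinity with $j$. So it is at least $1/(1-\eta)$ for some $\eta>0$. Let $E$ be a random set, independent of everything else, containing each cell independently with probability $1-\eta$.

\emph{The cells in $E$ nearly determine $\Gamma_A$.} By the choice of $\eta$, the variable $N_c\one_{c\in E}$ stochastically dominates $\mathrm{Poi}(\lambda_2)$. With auxiliary randomness we can therefore shorten the lists of the cells in $E$, and empty the others, so as to obtain data $Y^-$ distributed as the tagged model at intensity $\lambda_2$. Given this randomness and $E$, the data $Y^-$ are a function of $Y$, and also a function of $(\omega_E,\pi)$.

In particular, $(\pi',Y^-)$ has the same law as $(\pi,Y^-)$. Since $d\QQ/d\PP\le e^m$, Jensen's inequality and Proposition \ref{prop:renyi} give
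\[
H_\QQ(T_A'\mid Y^-)\le\EE_\QQ\big[-\log P(T'_A\mid Y^-)\big]\le\frac1\theta\log\EE_\QQ\big[P(T'_A\mid Y^-)^{-\theta}\big]\le\delta|A|+\frac m\theta .
\]
Under $\QQ$, the frames $\pi$ and the auxiliary randomness are independent of $(\omega,X,E)$, so we may condition on them freely. As $\Gamma_A$ is a function of $(\pi,T_A')$, it follows that
\begin{equation}\label{eq:cond}
H_\QQ(\Gamma_A\mid\omega_E,E)\le\delta|A|+m/\theta .
\end{equation}

\emph{Removing the conditioning.} Let $\nu_0$ be the product law of $\omega$ and let $\nu$ be any other law. Their marginals on $E$ satisfy Shearer's inequality,
\begin{equation}\label{eq:shearer}
\EE_E\KL(\nu_E\,\|\,\nu_{0,E})\le(1-\eta)\KL(\nu\,\|\,\nu_0).
\end{equation}
To see this, expand both sides by the chain rule in a fixed order of the cells. By convexity, the term of a cell $c\in E$ can only grow when it is conditioned on all earlier cells instead of those in $E$.

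Apply \eqref{eq:shearer} to the law of $\omega$ under $\QQ[\,\cdot\mid\Gamma_A=u]$. Its relative entropy is at most $m-\log\QQ[\Gamma_A=u]$. Now average over $u$. The left side becomes at least $I_\QQ(\Gamma_A;\omega_E\mid E)$, so
\[
H_\QQ(\Gamma_A)-H_\QQ(\Gamma_A\mid\omega_E,E)\le(1-\eta)\big(m+H_\QQ(\Gamma_A)\big).
\]
Together with \eqref{eq:cond}, this proves the claim with $C_1=(1+1/\theta)/\eta$.
\end{proof}

\subsection{Global Analysis}
If $X$ differs at the two ends of a chain of sites, then it differs across some link of the chain. The next lemma finds such links while multiplying the cost by a factor that does not depend on the length of the chain.

\begin{lemma}\label{lem:zoom}
Let $K\ge2$ and $\delta\le1/(160C_1K)$. Let $\nu$ be a probability measure on a finite family of chains $\zeta=(z_0,\dots,z_K)$ whose links $(z_{i-1},z_i)$ are admissible. Suppose that $\cE\in\sigma(X)$ has cost $m$ and that
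\[
\sum_\zeta\nu(\zeta)\,\PP[X_{z_0}\ne X_{z_K}\mid\cE]\ge\tfrac12 .
\]
Then there are an event $\cE'\in\sigma(X)$ of cost $m'$ and a probability measure $\nu'$ on the links $(\zeta,i)$ such that
\[
m'+1\le21C_1(m+1),\qquad\nu'(\zeta,i)\le8\nu(\zeta),
\]
and $\PP[\Gamma_e=1\mid\cE']\ge\frac12$ for every link $e$ in the support of $\nu'$.
\end{lemma}
\begin{proof}
Let $\QQ=\PP[\,\cdot\mid\cE]$, let $\bar\nu(\zeta,i)=\nu(\zeta)/K$, and let $t=\lceil(m+1)/\delta\rceil$. Draw links $e_1,e_2,\dots$ independently from $\bar\nu$. The mean of $H_\QQ(\Gamma_{e_{i+1}}\mid\Gamma_{e_1},\dots,\Gamma_{e_i})$ is non-increasing in $i$. By Proposition \ref{prop:entropy}, these means for $0\le i<t$ sum to at most $C_1(\delta t+m)$. Hence there is a fixed list $A$ of $t$ links such that $U:=\Gamma_A$ satisfies
\begin{equation}\label{eq:pin}
H_\QQ(U)\le2C_1(m+1),\qquad\EE_{e\sim\bar\nu}H_\QQ(\Gamma_e\mid U)\le2C_1\delta .
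\end{equation}
Write $q_u(e):=\QQ[\Gamma_e=1\mid U=u]$, and consider three conditions on a value $u$:
\begin{enumerate}
\item $\sum_\zeta\nu(\zeta)\,\QQ[X_{z_0}\ne X_{z_K}\mid U=u]\ge\frac14$;
\item $-\log\QQ[U=u]\le20C_1(m+1)$;
\item $\EE_{e\sim\bar\nu}\min\{q_u(e),1-q_u(e)\}\le20C_1\delta$.
\end{enumerate}
The first holds with $\QQ$-probability at least $1/3$, because its left side lies in $[0,1]$ and has mean at least $1/2$. The binary entropy of $q$ is at least $\min\{q,1-q\}$. So by \eqref{eq:pin} and Markov's inequality, each of the other two fails with probability at most $1/10$. Fix $u$ satisfying all three, and let $\cE'=\cE\cap\{U=u\}$. Condition 2 bounds its cost.

Condition 1 implies $\EE_{\bar\nu}\,q_u\ge1/(4K)$. With condition 3,
\[
\bar\nu\{q_u\ge\tfrac12\}\ge\frac1{4K}-20C_1\delta\ge\frac1{8K}.
\]
Take $\nu'$ to be $\bar\nu$ conditioned on $\{q_u\ge\frac12\}$.
\end{proof}

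Fix $K$ and $\delta$ as in Lemma \ref{lem:zoom}. Take $r$ and $R(\cdot)$ from Proposition \ref{prop:local}, for any given $s$. For $J\ge1$, call a site \emph{interior} if all blocks within distance $R(K^J)$ of it lie in $\Lambda$. Two interior sites at $\ell^1$-distance at most $K^J$ form an admissible pair.

\begin{proposition}\label{prop:paths}
There is $b>0$, independent of $J$ and $\Lambda$, with the following property. Let $\gamma=(\gamma_0,\dots,\gamma_{K^J})$ be a random path of interior sites, independent of the model, whose steps have length $0$ or $1$. Suppose it traverses each lattice edge at most $\varrho$ times on average. If $\cE\in\sigma(X)$ has cost $m$ and $\PP[X_{\gamma_0}\ne X_{\gamma_{K^J}}\mid\cE]\ge\frac12$, then
\[
m+1\ge\frac{b}{2\varrho\,(168C_1)^J}.
\]
\end{proposition}
\begin{proof}
Cut $\gamma$ into $K$ equal segments, cut each of these into $K$ equal segments, and so on. Apply Lemma \ref{lem:zoom} $J$ times, regarding each segment as a chain whose links are its $K$ sub-segments. After $j$ applications we have a probability measure on pairs (path, segment of length $K^{J-j}$) that gives each pair at most $8^j$ times the probability of the path.

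In the end we obtain an event $\cE_*$ of cost $m_*$, and a probability measure $\nu$ on lattice edges, with
\[
m_*+1\le(21C_1)^J(m+1),\qquad\max_e\nu(e)\le w:=8^J\varrho,\qquad\sum_e\nu(e)\,\PP[\Gamma_e=1\mid\cE_*]\ge\tfrac12 .
\]
Steps of length $0$ get no mass, since $\Gamma$ vanishes on them. The last inequality implies
\begin{equation}\label{eq:third}
\PP\Big[\sum_e\nu(e)\Gamma_e\ge\tfrac14\Big]\ge\tfrac13e^{-m_*}.
\end{equation}

Let $\hat T_e$ be the estimate from Proposition \ref{prop:local}(a) with $\ell=1$. The indicator $\one\{\hat T_e\ne T_e\}$ has mean at most $\delta\le1/16$. It depends only on the independent variables attached to the blocks within distance $R(1)$ of $e$. Changing the variables of block $z$ thus changes $\sum_e\nu(e)\one\{\hat T_e\ne T_e\}$ by at most some $a_z$, where $\max_za_z\le C_2w$, $\sum_za_z\le C_2$, and $C_2$ depends only on $d$ and $R(1)$. By the bounded differences inequality,
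\[
\PP\Big[\sum_e\nu(e)\one\{\hat T_e\ne T_e\}\ge\tfrac18\Big]\le e^{-b/w},\qquad b:=\frac1{128\,C_2^2}.
\]
The same bound holds with $T'_e$ in place of $T_e$, because $(\pi',Y)$ has the law of $(\pi,Y)$. Since $\Gamma_e\le\one\{\hat T_e\ne T_e\}+\one\{\hat T_e\ne T'_e\}$, the left side of \eqref{eq:third} is at most $2e^{-b/w}$. Hence $b/w\le m_*+\log6\le2(m_*+1)$, which gives the claim.
\end{proof}

We can now prove the finite-size criterion. This is the step that uses $d\ge2$.

\begin{proposition}\label{prop:finite}
For every $\beta>0$, all large $r$ and all $s$, there is $L$ such that the following holds for every placement. If $v'-v$ is $L$ times a coordinate vector, then $T_{(v,v')}$ can be estimated with error probability at most $\beta$ from the data at intensity $\lambda_3$ in the blocks within distance $3L$ of $v$.
\end{proposition}
\begin{proof}
Let $K$ be a multiple of $d+1$ with $K^{d-1}\ge336C_1$, and let $\delta=\min\{1/(160C_1K),\beta/8\}$. Given $r$ and $s$, this fixes $R(\cdot)$ and $b$. Let $J$ be large, put $\ell=K^J/(d+1)$, and let $L\ge\ell+R(K^J)$ be a multiple of $\ell$. Take $\Lambda$ to be the union of the blocks within sup-distance $3L$ of $v$. Our estimate is $T'_{(v,v')}$, so we must show that $\PP[X_v\ne X_{v'}]\le\beta$.

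Group the sites into cubic \emph{boxes} of side $\ell$, and join boxes that share a face by a \emph{bond}. Call the bond between $B$ and $B'$ \emph{broken} if $X_z\ne X_{z'}$ for at least half of the pairs $(z,z')\in B\times B'$.

If a bond is not broken, then $X$ has the same strict majority value in both boxes. Indeed, the frequencies $u,u'$ of the values of $X$ in the two boxes satisfy $\sum_gu_gu_g'>\frac12$, so each has an entry above $\frac12$. If these were $u_g$ and $u'_h$ with $g\ne h$, the sum would be at most $u_g(1-u'_h)+(1-u_g)u'_h<\frac12$.

Fix $N$ bonds between boxes of interior sites, and let $\cE$ be the event that all of them are broken. Choose one of the bonds uniformly, and a uniform site in each of its boxes. Join the two sites by changing one coordinate at a time, and pad the path to $K^J$ steps. On each straight leg the other $d-1$ coordinates are independent and uniform on $\ell$ values, and each box belongs to at most $2d$ bonds. So we may take $\varrho=2d\,\ell^{1-d}/N$ in Proposition \ref{prop:paths}, which gives
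\begin{equation}\label{eq:peierls}
\PP[\cE]\le e^{1-b_JN},\qquad b_J:=\frac{b\,\ell^{d-1}}{4d\,(168C_1)^J}\ge\frac{b\,2^J}{4d\,(d+1)^{d-1}} .
\end{equation}

Consider a two-dimensional square of boxes that is centered at the box of $v$, has radius $2L/\ell$, and contains the box of $v'$. All its sites are interior. Suppose the boxes of $v$ and $v'$ are not connected by unbroken bonds in this square. Then they are separated by a self-avoiding dual path of broken bonds, which is either a circuit or joins two boundary points. If it has $N$ bonds, it crosses the segment between the two boxes within $N$ steps of one of its ends. There are at most $2N^23^N$ such paths. By \eqref{eq:peierls}, separation has probability at most $\sum_{N\ge1}2N^23^Ne^{1-b_JN}$, which is below $\beta/2$ for large $J$.

If there is no separation, the two boxes have the same strict majority value. By \eqref{eq:gamma} and Markov's inequality, $X_v$ fails to be the strict majority value of its box with probability at most $2\delta$, and likewise for $v'$. In total, $\PP[X_v\ne X_{v'}]\le\beta/2+4\delta\le\beta$.
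\end{proof}

\subsection{Concluding that Optimal Recovery is Solvable}\label{sec:conclude}
The last ingredient is a multiscale synchronization routine, given in Appendix \ref{app:sync}.

\begin{lemma}\label{lem:sync}
There are $\beta_0,C_3>0$, depending only on $d$, and an algorithm running in time $O(M^d)$, with the following property. Let $(g_v)_{v\in[M]^d}$ be random elements of $S_k$. The algorithm receives $y_{vv'}\in S_k$ for all neighbors $v,v'$. Suppose that $y_{vv'}=g_vg_{v'}^{-1}$ unless $v$ or $v'$ is \emph{bad}. Suppose also that the event that $v$ is bad has probability at most $\beta\le\beta_0$, and is determined by independent variables attached to the vertices within sup-distance $5$ of $v$. Then, with probability tending to $1$ as $M\to\infty$, there is $h\in S_k$ such that the output satisfies $\hat g_v=g_vh$ for all but $C_3\beta M^d$ vertices.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
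Choose $\lambda_0\in(\lambda_c,\lambda)$ with $\lambda_0\xi(\lambda_0)/\lambda\ge\xi(\lambda-)-\epsilon/2$, and let $\beta\le\beta_0$ and $\delta$ be small. Choose $r$ large enough for Proposition \ref{prop:local}(b), and for Proposition \ref{prop:finite} with error $\beta/(4d)$. Take $s$ from Lemma \ref{lem:sim}, and then $L$ from Proposition \ref{prop:finite}. Choose the tables of Section \ref{sec:complexity} so accurate that they at most double these errors.

Call $v\in L\ZZ^d$ bad if one of the $2d$ estimates of Step 2 involving it is wrong. This has probability at most $\beta$, and depends only on the territories within distance $5$ in the coarse lattice. By Lemma \ref{lem:sync}, with high probability there is $h$ such that $\hat\pi_v=\pi_vh$ in all but a fraction $C_3\beta$ of the territories. By Cauchy--Schwarz and the law of large numbers, the exceptional territories hold at most $(\lambda+1)\sqrt{C_3\beta}\,n$ nodes with high probability.

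The numbers of nodes labeled correctly by Step 3 in the different territories are finitely dependent and have bounded variance. Their sum is therefore at least $(\lambda_0\xi(\lambda_0)-2\delta-o(1))n$ with high probability. Each such node outside the exceptional territories receives the final label $h^{-1}(Z_x)$. Hence, with high probability,
\[
\acc(\tau)\ge\frac{\lambda_0\xi(\lambda_0)-2\delta-(\lambda+1)\sqrt{C_3\beta}}{\lambda}-o(1).
\]
This exceeds $\xi(\lambda-)-\epsilon$ when $\beta$ and $\delta$ are small.
\end{proof}

\section{Lower Bound for Community Detection}\label{sec:lower}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Choose $t$ with $\xi_t(\lambda)\le\xi(\lambda)+\epsilon/4$, and let $M$ be a large integer. Call a cell a \emph{corridor} if some coordinate of its index is a multiple of $M$. The corridors cut space into cubic \emph{rooms}. Let $\mathcal G$ be generated by $\phi$, $G$ and the labels in the corridors. Given $\mathcal G$, the labels in different rooms are independent. Put
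\[
\Sigma_n:=\sum_{x\in\phi_n}\max_a\PP[Z_x=a\mid\mathcal G].
\]

If $x$ is farther than $t$ from the corridors, then $\mathcal G$ reveals only labels at distance at least $t$ from $x$. By Jensen's inequality and the Campbell--Mecke formula, $\EE\Sigma_n\le\lambda n(\xi(\lambda)+\epsilon/2)$ when $M$ and $n$ are large. The contributions of the rooms to $\Sigma_n$ are finitely dependent with bounded variance, so $\Sigma_n-\EE\Sigma_n=o(n)$ in probability.

Fix an estimator $\tau$ and a permutation $g$. Given $\mathcal G$ and the randomness of the estimator, $\#\{x\in\phi_n:g(\tau_x)=Z_x\}$ is a sum of independent contributions of the rooms, plus a known term from the corridors. Its conditional mean is at most $\Sigma_n$, and its conditional variance has expectation $O(n)$. Chebyshev's inequality and a union bound over $g\in S_k$ finish the proof.
\end{proof}

\section{Related Work}\label{sec:related}

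The model and the information flow problem are due to \cite{SB,ABS}. The exact recovery threshold conjectured in \cite{ABS} for logarithmic degrees was established by Gaudio, Niu and Wei \cite{GNW}, and extended in \cite{AKL,GGNW,GJ}. The algorithm of \cite{GJ} also assumes bounded range and bounded likelihood ratios. At bounded degree, \cite{ABS} gives a percolation lower bound and an algorithm for large $\lambda$, which match when the connection functions are indicators of balls. Sharper percolation bounds for synchronization problems appear in \cite{AB,PW}.

The closest results concern models with side information. El Alaoui and Montanari \cite{EM} showed that local algorithms are nearly optimal on amenable graphs if a small fraction of the labels is revealed. The boundary entropy count in Lemma \ref{lem:genie} follows their idea. Revealed labels give all regions a common frame, so walls play no role in their setting. El Alaoui \cite{EA} studied $\ZZ_2$ synchronization on $\ZZ^d$ by renormalizing with posterior samples. His theorem requires additional pairwise observations of long range, and is conditional on a regularity assumption for a free energy. Theorem \ref{thm:main} needs neither, although it concerns the Poisson model and not the lattice. Lemma \ref{lem:sync} is in the spirit of the multiscale algorithm of \cite{AMMSS} and of G\'acs's treatment of sparse errors \cite{Gacs}.

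Proposition \ref{prop:finite} plays the role of the theorem of Grimmett and Marstrand \cite{GM}, from which we borrow the use of seeds and of small increases of the parameter. See \cite{Bod} for the Ising ferromagnet and \cite{DERST} for a recent proof for percolation. Several of our tools are standard. Inequality \eqref{eq:shearer} goes back to \cite{CGFS}, the sampling step \eqref{eq:pin} is the pinning argument of \cite{Mon,RT}, and integrating an entropy inequality along a curve is familiar from hypercontractivity \cite{BGL}. Comparisons between list decoding and unique decoding at nearby noise levels \cite{PSW} are related in spirit. To our knowledge, Proposition \ref{prop:entropy} and its use across scales are new.

\section{Conclusions and Open Problems}

Under Assumption \ref{ass}, a single threshold governs information flow from infinity, weak recovery and linear-time recovery, and a single function gives the optimal accuracy away from its jumps. The proof gives no closed form for $\lambda_c$ and no useful bound on the constant in the running time. The following questions remain.

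\medskip
\emph{1) What happens at the exceptional intensities? -} The results say nothing sharp at a jump of $\xi$, and do not decide whether weak recovery is solvable at $\lambda_c$. It is natural to guess that $\xi$ is continuous for $k=2$.

\medskip
\emph{2) Unbounded range and hard constraints -} The framework of \cite{ABS} allows all integrable connection functions, including $f_{out}=0$. Proposition \ref{prop:renyi} uses both bounded range and bounded likelihood ratios, and we have not removed either.

\medskip
\emph{3) Lattice synchronization -} Lemmas \ref{lem:sim} and \ref{lem:genie} rely on rare regions of high density. A substitute would be needed to treat the nearest-neighbor model of \cite{AMMSS,EA}.

\medskip
\emph{4) The subcritical phase -} Does $\xi_t(\lambda)-1/k$ decay exponentially in $t$ for every $\lambda<\lambda_c$?

\appendix

\section{Proof of Lemma \ref{lem:partition}}\label{app:partition}
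Regard $h:=f_{in}-f_{out}$ and $\bar f:=(f_{in}+(k-1)f_{out})/k$ as radial functions on $\RR^d$. Let $A_{xw}$ be the indicator of an edge. Given the locations and labels, $A_{xw}-\bar f(x-w)$ has mean $h(x-w)(\one\{Z_x=Z_w\}-1/k)$. So for distinct nodes $x,y\in D$ and a new node $w$, the bounded variable
\[
h(x-w)\,h(y-w)\,\big(A_{xw}-\bar f(x-w)\big)\big(A_{yw}-\bar f(y-w)\big)
\]
has mean
\[
\frac{\psi(x-y)}{k|D^+|}\Big(\one\{Z_x=Z_y\}-\frac1k\Big),\qquad\text{where }\psi(v):=\int h(w)^2h(w+v)^2\,dw .
\]
The function $\psi$ is continuous and $\psi(0)>0$, so $\psi$ is bounded away from zero on a ball of some radius $\rho>0$. By Hoeffding's inequality, the sign of the sum over many new nodes tells whether $Z_x=Z_y$. The error tends to zero uniformly over pairs with $|x-y|\le\rho$.

Cut $D$ into small cubes of diameter at most $\rho/2$. Take $n_1$ so large that, with probability at least $1-\delta/2$, each small cube receives every label among the first $n_1$ new nodes. On this event, two nodes of $V$ share a label if and only if they are joined by a chain of these new nodes, in $D$, along which consecutive nodes are within distance $\rho$ and share a label. Use the other $n_0-n_1$ new nodes to run the at most $(M+n_1)^2$ tests required. For large $n_0$, all the tests are correct with probability at least $1-\delta/2$. \qed

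\section{Proof of Lemma \ref{lem:sync}}\label{app:sync}
Let $q=100d$. If $M<q$, propagate the values $y$ along a spanning tree. Otherwise cut $[M]^d$ into $\lfloor M/q\rfloor^d$ boxes of side $q$, letting the last box in each direction absorb the remainder. For a box $u$, let $u^+$ be the union of $u$ and the boxes touching it.

\emph{The algorithm.} By exhaustive search, find $h^u:u^+\to S_k$ with $h^u_v(h^u_{v'})^{-1}=y_{vv'}$ on all edges of $u^+$. If there is none, find one that satisfies this on all edges avoiding some cube of side $11$. If that also fails, take $h^u$ arbitrary. For adjacent boxes, let $y'_{uu'}$ be the most frequent value of $(h^u_v)^{-1}h^{u'}_v$ over $v\in u$. Solve the instance $y'$ recursively to get $\hat g'$, and output $\hat g_v=h^u_v\hat g'_u$ for $v\in u$. The total time is $O(M^d)$.

\emph{The new instance.} Call $u$ bad if $u^+$ contains two bad vertices at sup-distance more than $10$. This has probability at most $(4q)^{2d}\beta^2$, and is determined by the variables in the boxes within distance $2$ of $u$.

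If $u$ is not bad, the bad vertices of $u^+$ fit in a cube of side $11$, so the search succeeds. Consider this cube and the one used by the search. Call a vertex \emph{clear} if, along each axis, its coordinate avoids the projections of both cubes. Since $d\ge2$, any two clear vertices of $u^+$ are joined by a path that avoids both cubes. So there is $a_u\in S_k$ with $h^u_v=g_va_u$ for every clear $v$, and these form a fraction at least $1-22d/q>3/4$ of each box in $u^+$.

It follows that $y'_{uu'}=a_u^{-1}a_{u'}$ when neither box is bad. The new instance therefore satisfies the hypotheses of the lemma, with hidden values $a_u^{-1}$ (arbitrary for bad boxes). If $\beta\le\beta_0:=\frac12(4q)^{-2d}$, then the probability of being bad at level $i$ of the recursion is at most $2^{-i}\beta$.

\emph{The output.} If $u^+$ has no bad vertex, then $h^u_v=g_va_u$ on all of $u$. Say that $v$ is \emph{affected} at level $i$ if the set $u^+$ associated with its level-$i$ ancestor contains a bad vertex of level $i$. At the last level, use the whole instance in place of $u^+$. By induction from the last level, there is $h$ such that $\hat g_v=g_vh$ for every unaffected $v$.

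A vertex is affected at level $i$ with probability at most $(4q)^d2^{-i}\beta$. For each fixed $i$ these events are finitely dependent, so the law of large numbers applies to them. The levels above $i_0$ together affect an expected fraction at most $(4q)^d2^{-i_0}\beta$. Letting $M\to\infty$ and then $i_0\to\infty$ proves the lemma with $C_3=3(4q)^d$. \qed

\section{Non-triviality of the Threshold}\label{app:nontrivial}
For small $\lambda$, the graph joining all nodes within distance $1$ has only finite components. Renaming the communities on the component of the origin preserves the law of the labeled graph, so $\xi(\lambda)=1/k$. Hence $\lambda_c>0$.

For the other bound, mark a sub-process of the nodes whose intensity $\mu$ is so large that a cell contains marked nodes of all $k$ labels with probability close to $1$. In such a cell $v$, let $g_v\in S_k$ number the communities in their order of first appearance among the marked nodes. The labels $g_v(Z_x)$ of the marked nodes, and the permutations $g_vg_{v'}^{-1}$ for adjacent cells, are functions of local partitions. For $\lambda$ large enough, Lemma \ref{lem:partition} computes them from the unmarked nodes with small error probability. Lemma \ref{lem:sync} then labels a fraction close to $1$ of the marked nodes correctly, up to a common permutation. Guessing the other labels at random gives accuracy bounded away from $1/k$. By Theorem \ref{thm:lower}, $\xi(\lambda)>1/k$, so $\lambda_c<\infty$. \qed

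\end{document}
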